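\documentclass{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Adm}{\mathcal{A}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\begin{document}

\title{The scaling limit of the Abelian sandpile on Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the single-source Abelian sandpile has a scaling limit on every
Cayley graph of a discrete Heisenberg group, of any dimension. This carries the
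theorem of Pegden and Smart beyond virtually abelian groups. For the standard
generators of the first Heisenberg group we identify the limit and show that its
density is constrained by the arithmetic of the vertical derivative of the odometer.
The density equals $2$ where this derivative is irrational and is at most $2+1/q$
where it is rational with denominator $q$. It exceeds $2$ on a set of positive
measure.\\
\textbf{MSC} (2020): 60K35, 35R03, 35D40, 35R35, 20F18.\\
\textbf{Keywords}: Abelian sandpile, Heisenberg group, scaling limit, viscosity
solutions.
\end{abstract}

\section{Introduction}

In the Abelian sandpile \cite{BTW} on an infinite connected $d$-regular graph, a
vertex holding at least $d$ chips may \emph{topple}, sending one chip to each
neighbour. Start with $n$ chips at a vertex $e$ and topple for as long as possible.
Neither the final configuration $\sigma_n$ nor the \emph{odometer} $u_n$, which
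counts the topplings at each vertex, depends on the order of the topplings
\cite{Dhar}. If $\Delta$ is the graph Laplacian, the least action principle
\cite{FLP} says that
\begin{equation}\label{least}
u_n=\min\{w\ge0:\ w\text{ integer valued},\ n\chi_{\{e\}}+\Delta w\le d-1\},
\end{equation}
and $\sigma_n=n\chi_{\{e\}}+\Delta u_n$. The basic asymptotic question is whether
$u_n$ and $\sigma_n$ converge after rescaling.

On $\Z^m$ this was settled by Pegden and Smart \cite{PS}. The limit solves an
obstacle problem governed by the set of matrices $A$ for which some $w:\Z^m\to\Z$
satisfies
\begin{equation}\label{euclid}
\Delta w\le 2m-1,\qquad w(x)\ge\tfrac12Ax\cdot x .
\end{equation}
For $m=2$, Levine, Pegden and Smart described this set by an Apollonian circle
packing \cite{LPS1}, \cite{LPS2}. The theory has been extended to random backgrounds
\cite{BR1} and to other periodic Euclidean graphs, see \cite{BR2} and the survey
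\cite{LP}. Outside the Euclidean setting there are shape theorems for special graphs,
such as the Sierpi\'nski gasket \cite{CK} and the comb \cite{KSU}. To our knowledge,
convergence was open for every group of polynomial growth which is not virtually
abelian.

Here we prove convergence for all discrete Heisenberg groups and all finite symmetric
generating sets (Theorem~\ref{main1}). More generally, the result covers every
finitely generated torsion-free nilpotent group with infinite cyclic commutator
subgroup.

Let us explain what changes with respect to $\Z^m$. Subsequential limits exist by
potential theory, and the problem is to compare limits along different sequences of
scales. In \cite{PS} a finite piece of one odometer is turned into a global solution
of \eqref{euclid} by taking the minimum of its translated and tilted copies. A
strictly convex quadratic correction hides the boundary of each copy behind the other
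copies. On a Heisenberg group the vertical variable $z$ has degree two, so
polynomials of degree two are affine in $z$, and no such correction can hide the top
and the bottom of a copy. Moreover, the vertical slope $b=\partial_zu$ enters the
limit equation together with the horizontal Hessian, and it does so discontinuously.

We treat irrational and rational slopes separately. If $b$ is irrational, no path of
edges with integer increments joins two points of the same vertical line. This leaves
room to bend a microscopic pattern in the vertical direction, and so to localize it.
If only rational slopes occur where two limits touch, we show that the limits are
separated by quadratic polynomials along a whole vertical segment. We then compare
the discrete functions on a long thin column, after extending one of them
periodically. Two devices from the theory of viscosity solutions are used:
regularization by left translations, as in Wang \cite{Wang}, and a version of the
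constancy argument developed by Giga and Giga \cite{GG} for crystalline curvature.

For the standard Cayley graph of the first Heisenberg group, where $d=4$, we obtain
more (Theorem~\ref{main2}). The limiting odometer $u$ is the least supersolution of a
differential inclusion, and the limiting density $\sigma$ satisfies
\begin{equation}\label{thomae}
2\le\sigma\le2+\Theta(\partial_zu)\qquad\text{a.e. in }\{u>0\}.
\end{equation}
Here $\Theta$ is Thomae's function: $\Theta(b)=1/q$ if $b$ is rational with least
positive denominator $q$, and $\Theta(b)=0$ if $b$ is irrational. The correction
$\Theta$ cannot be dropped. For another setting where the supply of integer valued
functions with controlled Laplacian differs sharply from that on $\Z^m$, see the work
\cite{BCD} on percolation clusters.

Our treatment of rational slopes uses that there is a single vertical direction.
Nilpotent groups with a larger commutator subgroup are not covered.

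\section{Preliminaries and Main Results}

Subsection~\ref{groups} describes the groups and states the analytic results that we
quote. Subsection~\ref{stable} gives the discrete comparison principle, and
Subsection~\ref{results} contains the theorems.

\subsection{Heisenberg groups and Green functions}\label{groups}

\textbf{Groups and lattices.} Let $\omega\ne0$ be a skew-symmetric bilinear form on
$\R^m$, and let $\G=\R^m\times\R$ with the product
\[
(x,z)(x',z')=\bigl(x+x',\,z+z'+\tfrac12\omega(x,x')\bigr).
\]
We write $g=(x,z)$, or $g=(x_g,z_g)$, and denote by $|g|$ the Euclidean norm. The
identity is $e=(0,0)$, and $g^{-1}=-g$. The elements $\tau^t=(0,t)$ are central. The
dilations $D_R(x,z)=(Rx,R^2z)$ are automorphisms, and the homogeneous dimension is
$Q=m+2\ge4$.

Let $\Gamma$ be a subgroup of $\G$ which projects onto $\Z^m$ and meets the vertical
axis in $\{\tau^k:k\in\Z\}$. By Malcev's embedding theorem, every finitely generated
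torsion-free nilpotent group with infinite cyclic commutator subgroup has this form.
Fix a finite symmetric generating set $S\subset\Gamma\setminus\{e\}$, and put $d=\#S$
and
\[
\Delta w(g)=\sum_{s\in S}\bigl(w(gs)-w(g)\bigr).
\]
The word length $|g|_S$ is comparable to $|x|+|z|^{1/2}$, and the ball of radius
$R\ge1$ has cardinality comparable to $R^Q$. For $E\subset\Gamma$ we write
$\partial E=ES\setminus E$. The \emph{standard graph} is the case $m=2$,
$\omega=\det$, $S=\{(\pm e_1,0),(\pm e_2,0)\}$.

\textbf{Jets.} Let $X_i\phi(g)$ and $\nabla_H^2\phi(g)$ be the partial derivatives
and the Hessian of $y\mapsto\phi(g\,(y,0))$ at $y=0$. Set
\[
J\phi=(\nabla_H^2\phi,\partial_z\phi),\qquad
\LL\phi=\tfrac12\sum_{s\in S}\nabla_H^2\phi\,x_s\cdot x_s .
\]
These operators commute with left translations. The operator $\LL$ is a
sub-Laplacian, equal to $X_1^2+X_2^2$ for the standard graph. For a symmetric matrix
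$A$ and $b\in\R$, the polynomial $P_{A,b}(x,z)=\frac12Ax\cdot x+bz$ has constant jet
$(A,b)$, and
\begin{equation}\label{cocycle}
P_{A,b}(hg)=P_{A,b}(h)+P_{A,b}(g)+Ax_h\cdot x+\tfrac b2\,\omega(x_h,x).
\end{equation}
If $\phi$ is smooth and $\phi_R=R^2\phi\circ D_{1/R}$, Taylor's formula gives
\begin{equation}\label{taylor}
\phi_R(hg)=\phi_R(h)+a\cdot x+P_{J\phi(D_{1/R}h)}(g)+O(1/R),
\end{equation}
with $a=a(h,R)\in\R^m$, uniformly for $g$ and $D_{1/R}h$ in compact sets. In
particular $\Delta\phi_R=(\LL\phi)\circ D_{1/R}+O(1/R)$.

\textbf{Green functions.} Part (i) below follows by summing over time the Gaussian
bounds of \cite[Theorem 5.1]{HSC} for the lazy random walk and its gradient. For (ii)
and (iii) see \cite{Fol} and \cite[Chapter 5]{BLU}.

\begin{theorem}\label{green}
\begin{itemize}
\item[(i)] There is $\mathcal G:\Gamma\to[0,\infty)$ with
$\Delta\mathcal G=-\chi_{\{e\}}$ and, for $s\in S$,
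\[
\mathcal G(g)\le C(1+|g|_S)^{2-Q},\qquad
|\mathcal G(gs)-\mathcal G(g)|\le C(1+|g|_S)^{1-Q}.
\]
\item[(ii)] There is a positive $\Phi\in C^\infty(\G\setminus\{e\})$ with
$\Phi\circ D_R=R^{2-Q}\Phi$ and $\LL\Phi=-\delta_e$. Every compactly supported
distribution $u$ satisfies $u=-(\LL u)*\Phi$.
\item[(iii)] If $u$ and $\LL u$ are locally bounded in an open set, then $X_iu$ and
$X_iX_ju$ belong to $L^p_{\mathrm{loc}}$ there for every $p<\infty$.
\end{itemize}
\end{theorem}

\textbf{Semiconvex functions.} We call $F$ semiconvex if locally $F+C|\cdot|^2$ is
convex for some $C$. Its gradient is continuous on the set where it exists. If a sum
of two semiconvex functions has a local maximum, both are differentiable at that
point. We also use the theorems of Alexandrov and Jensen
\cite[Theorem A.2, Lemma A.3]{CIL} in the following form. A semiconvex $F$ is twice
differentiable almost everywhere. If it has a local maximum at $g_0$, there are points
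$g_i\to g_0$ of twice differentiability with $\nabla^2F(g_i)\le o(1)\Id$, and they
can be chosen outside any given null set.

\subsection{Stable and minimal functions}\label{stable}

It will be important to extend the constraint in \eqref{least} to real valued
functions.

\begin{definition}
A real function $w$ is \emph{stable} at $g\in\Gamma$ if
\[
\sum_{s\in S}\lceil w(gs)-w(g)\rceil\le d-1 .
\]
A function $u:\Gamma\to\Z$ is \emph{minimal} on $F\subset\Gamma$ if
\begin{equation}\label{minimal}
\max_E(u-w)\le\max_{\partial E}(u-w)
\end{equation}
for every finite nonempty $E\subset F$ and every $w:E\cup\partial E\to\R$ which is
stable on $E$.
\end{definition}

Minimality is a version, with real competitors, of the recurrence property in
\cite{PS2}. A stable function satisfies $\Delta w\le d-1$. Stability is preserved by
left translations and by adding $c+k\cdot x$ with $c\in\R$, $k\in\Z^m$. Since the
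ceiling is nondecreasing and lower semicontinuous, it is also preserved by finite
minima and by finite pointwise limits.

If $\Delta w(g)\le C$ and $w\ge-M$ at the neighbours of $g$, then
\begin{equation}\label{harnack}
w(gs)\le d\,w(g)+C+(d-1)M\qquad(s\in S).
\end{equation}

\begin{lemma}\label{basic}
\begin{itemize}
\item[(i)] Suppose that $w_j(e)=0$ and that, for each $g\in\Gamma$, the sequence
$w_j(g)$ is bounded below and $w_j$ is stable at $g$ for large $j$. Then a
subsequence converges pointwise to a function stable on $\Gamma$.
\item[(ii)] The odometer $u_n$ is stable on $\Gamma$ and minimal on
$\{u_n>0\}\setminus\{e\}$.
\end{itemize}
\end{lemma}
\begin{proof}
For (i), iterate \eqref{harnack} along paths from $e$ to get pointwise upper bounds.
In (ii), stability is clear. Suppose that \eqref{minimal} fails, and let $T\subset E$
be the set of maximum points of $u_n-w$. For $g\in T$ we have
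$u_n(gs)-u_n(g)\le w(gs)-w(g)$, strictly if $gs\notin T$. Hence
\[
\Delta(u_n-\chi_T)(g)\le\sum_{s\in S}\lceil w(gs)-w(g)\rceil\le d-1 .
\]
Outside $T$, subtracting $\chi_T$ does not increase the Laplacian. As $e\notin T$ and
$u_n-\chi_T\ge0$, this contradicts \eqref{least}.
\end{proof}

\begin{definition}
Let $v$ be continuous on an open set $\Omega\subset\G$. We say that functions
$v_j:\Gamma\to\Z$ \emph{converge to $v$ at the scales} $R_j\to\infty$ if, for every
compact $K\subset\Omega$,
\[
\sup_{g\in\Gamma\cap D_{R_j}K}\bigl|R_j^{-2}v_j(g)-v(D_{1/R_j}g)\bigr|\to0 .
\]
We call $v$ a \emph{stable limit} (a \emph{minimal limit}) if there is such a
sequence with $v_j$ stable (minimal) on $\Gamma\cap D_{R_j}K$ for each $K$ and all
large $j$.
\end{definition}

Both classes are preserved by adding constants. They are preserved by left translation
by any $h\in\G$: use $v_j(h_j\,\cdot)$ with $h_j\in\Gamma$ and $D_{1/R_j}h_j\to h$.
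They are also preserved by $v\mapsto\lambda^2v\circ D_{1/\lambda}$: use the scales
$R_j/\lambda$.

The following set plays the role of \eqref{euclid}.

\begin{definition}\label{admissible}
A pair $(A,b)$ belongs to $\Adm$ if there are $a\in\R^m$ and $f:\Z^m\to[0,\infty)$,
with $f(0)=0$, such that $P_{A,b}(x,z)+a\cdot x+f(x)$ is stable on $\Gamma$. A
continuous function $v$ is a \emph{supersolution} if $J\phi(g)\in\Adm$ whenever
$\phi$ is smooth and $v-\phi$ has a local minimum at $g$.
\end{definition}

Since $a$ may be taken in $[0,1]^m$, Lemma~\ref{basic}(i) shows that $\Adm$ is closed.

\subsection{Main results}\label{results}

\begin{theorem}\label{main1}
Let $\Gamma$ and $S$ be as above and let $R_n=n^{1/Q}$. There are a nonnegative
$u\in C(\G\setminus\{e\})$ and a function $\sigma\in L^\infty(\G)$, both with bounded
support, such that $u-\Phi$ is bounded, $\sigma=\delta_e+\LL u$, and as $n\to\infty$:
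\begin{itemize}
\item[(i)] $u_n$ converges to $u$ on $\G\setminus\{e\}$ at the scales $R_n$;
\item[(ii)] for every $\phi\in C(\G)$,
\[
\frac1n\sum_{g\in\Gamma}\sigma_n(g)\phi(D_{1/R_n}g)\to\int_\G\sigma\phi\,dx\,dz;
\]
\item[(iii)] $D_{1/R_n}\{u_n>0\}$ converges to $\overline{\{u>0\}}$ in the Hausdorff
distance.
\end{itemize}
\end{theorem}

For the standard graph, Theorem~\ref{green}(iii) shows that
$\partial_zu=[X_1,X_2]u$ is a locally integrable function on $\G\setminus\{e\}$.

\begin{theorem}\label{main2}
For the standard graph the following hold.
\begin{itemize}
\item[(i)] The density satisfies \eqref{thomae}, and $\sigma=0$ a.e.\ in $\{u=0\}$.
\item[(ii)] The set $\{\sigma>2\}$ has positive measure.
\item[(iii)] The function $u$ is the least nonnegative supersolution $v$ on
$\G\setminus\{e\}$ for which $v-\Phi$ is bounded below.
\end{itemize}
\end{theorem}

\begin{remark}{\rm
By (i) and (ii), $\partial_zu$ equals some fixed rational number on a subset of
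$\{u>0\}$ of positive measure. We do not determine which rational numbers occur in
this way, nor the measure of the set where $\partial_zu$ is irrational.
}\end{remark}

\section{Proof of Theorem~\ref{main1}}\label{proof1}

We first obtain limits along subsequences. The rest of the section shows that they
coincide.

\begin{lemma}\label{compact}
Every sequence $n\to\infty$ has a subsequence along which the conclusions of
Theorem~\ref{main1} hold for some $u$ and $\sigma$. The function $u$ is a stable limit
on $\G\setminus\{e\}$ and a minimal limit on $\{u>0\}$.
\end{lemma}
\begin{proof}
Write $R=R_n$. Since $u_n$ has finite support,
\[
u_n(g)=n\,\mathcal G(g)-\sum_{h\in\Gamma}\sigma_n(h)\,\mathcal G(h^{-1}g).
\]
We have $0\le\sigma_n\le d-1$ and $\sum\sigma_n=R^Q$. Using Theorem~\ref{green}(i),
and splitting the sum at $|h^{-1}g|_S=R$, we find
\begin{equation}\label{apriori}
u_n(g)\le Cn(1+|g|_S)^{2-Q},\quad
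|u_n(gs)-u_n(g)|\le Cn(1+|g|_S)^{1-Q}+CR .
\end{equation}

We next show that, if $u_n(g_0)>0$ and $1\le\rho\le|g_0|_S-2$, then
\begin{equation}\label{growth}
\max\{u_n(g):\ |g_0^{-1}g|_S\le\rho+2\}\ge c\rho^2 .
\end{equation}
If some endpoint of an edge topples, the last chip to cross that edge is never
followed by a toppling of the vertex receiving it. So $\sigma_n$ does not vanish at
both endpoints. Put $\tilde u(g)=\sum_s(u_n(g)+u_n(gs))$. When $|g|_S\ge2$ and
$\tilde u(g)>0$, it follows that
\[
\Delta\tilde u(g)=\sum_{s\in S}\bigl(\sigma_n(g)+\sigma_n(gs)\bigr)\ge1 .
\]
By \eqref{taylor} and homogeneity, $N=(|x|^4+z^2)^{1/2}$ satisfies
$|\Delta N|\le C_0$ on $\Gamma$. Let $B$ be the word ball of centre $g_0$ and radius
$\rho$. The maximum of $\tilde u-N(g_0^{-1}\cdot)/(2C_0)$ over $B\cup\partial B$ is
positive. It is not attained in $B$, where the Laplacian at a maximum point would be
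at least $1/2$. This proves \eqref{growth}.

Taking $\rho=|g_0|_S/2$ and using \eqref{apriori}, we see that $u_n$ and $\sigma_n$
are supported in $\{|g|_S\le CR\}$. By \eqref{apriori}, the Arzel\`a--Ascoli theorem
and weak compactness, (i) and (ii) hold along a subsequence, with
$0\le\sigma\le d-1$. For a test function $\phi$, summation by parts gives
\[
\frac1n\sum_\Gamma\sigma_n\,\phi\circ D_{1/R}
=\phi(e)+R^{-Q}\sum_\Gamma R^{-2}u_n\,\Delta\phi_R .
\]
By \eqref{apriori}, the ball $\{|g|_S\le\varepsilon R\}$ contributes
$O(\varepsilon^2)$ to the last term. Hence $\sigma=\delta_e+\LL u$, and
$u-\Phi=-\sigma*\Phi$ is bounded. In particular $e\in\overline{\{u>0\}}$, and (iii)
follows from (i) and \eqref{growth}. The last assertion is Lemma~\ref{basic}(ii).
\end{proof}

The next proof takes an infimum over translates, as is done in \cite[Section 3]{LPS1}
to produce periodic patterns.

\begin{proposition}\label{super}
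Every stable limit is a supersolution.
\end{proposition}
\begin{proof}
Let $v_j$ converge to $v$ as in the definition, and let $v-\phi$ have a local minimum
at $g_0$, with $J\phi(g_0)=(A,b)$. Subtracting $|g-g_0|^4$ from $\phi$ makes the
minimum strict on a compact neighbourhood $K$. Let $g_j$ minimize $v_j-\phi_{R_j}$ on
$\Gamma\cap D_{R_j}K$, so that $D_{1/R_j}g_j\to g_0$. By \eqref{taylor} there are
$k_j\in\Z^m$ and $a_j\in[0,1]^m$ such that, for each fixed $g$,
\[
v_j(g_jg)-v_j(g_j)-k_j\cdot x\ge P_{A,b}(g)+a_j\cdot x-o(1).
\]
Lemma~\ref{basic}(i) gives a stable $w\ge P_{A,b}+a\cdot x$ with $w(e)=0$. The
function $w_0(g)=\inf_{k\in\Z}(w(\tau^kg)-kb)$ has the same properties, and $w_0-bz$
depends only on $x$. Thus $(A,b)\in\Adm$.
\end{proof}

In the next two propositions $\eta>0$ is given, and we set
\[
\beta(x)=\sqrt m\,|x|-\frac\eta2|x|^2,\qquad L=3+\frac m{2\eta}.
\]
We fix $r>0$ so that
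\begin{equation}\label{beta}
\beta\le L-3\ \text{ everywhere},\qquad\beta(x)\le-3\ \text{ for }|x|>r,
\end{equation}
and put $r'=r+\max_s|x_s|$.

\begin{proposition}[Irrational slopes]\label{irrational}
Let $(A,b)\in\Adm$ with $b$ irrational, and let $\eta>0$. There is $\varepsilon>0$
with the following property. If $u$ is a minimal limit and $\phi$ is smooth with
\[
\nabla_H^2\phi(g_0)\le A-\eta\,\Id,\qquad|\partial_z\phi(g_0)-b|\le\varepsilon,
\]
then $u-\phi$ does not have a local maximum at $g_0$.
\end{proposition}
\begin{proof}
Let $w_0=P_{A,b}+a\cdot x+f$ be as in Definition~\ref{admissible}. Call an edge
\emph{rigid} if the increment of $w_0$ along it is an integer. The graph with vertex
set $\Gamma$ formed by the rigid edges is invariant under $\tau=\tau^1$. For
$k\in\Z\setminus\{0\}$ the points $g$ and $g\tau^k$ lie in different components,
because $kb\notin\Z$. Hence the powers of $\tau$ permute the components freely.
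Choosing one component in each orbit, we obtain $\ell:\Gamma\to\Z$ which is constant
on components and satisfies
\[
\ell(e)=0,\qquad\ell(g\tau)=\ell(g)+1 .
\]

Put $w=w_0+2\varepsilon|\ell|$. Its increments agree with those of $w_0$ on rigid
edges. The column $\{|x|\le r'\}$ contains finitely many orbits of vertices and edges.
So in this column $\ell-z$ and the increments of $\ell$ are bounded, while the
noninteger increments of $w_0$ stay away from $\Z$. For small $\varepsilon$ the
increments of $w$ and $w_0$ therefore have the same ceilings there, and
$2\varepsilon|\ell-z|\le1$. Thus $w$ is stable on $\{|x|\le r\}$, $w(e)=0$, and
\[
w\ge P_{A,b}+a\cdot x+2\varepsilon|z|-1\qquad\text{on }\{|x|\le r'\}.
\]

Suppose that $u-\phi$ has a local maximum at $g_0$, and let $u_j$ be the minimal
functions converging to $u$. As in Proposition~\ref{super}, there are $g_j$ with
$D_{1/R_j}g_j\to g_0$ and $a_j\in\R^m$ such that, for each fixed $g$,
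\[
u_j(g_jg)-u_j(g_j)\le P_{J\phi(g_0)}(g)+a_j\cdot x+o(1).
\]
Choose $k_j\in\Z^m$ with $|a_j-a-k_j|\le\sqrt m$, and let
$E=\{g\in\Gamma:|x|\le r,\ \varepsilon|z|\le L\}$. On $E\cup\partial E$,
\[
u_j(g_jg)-u_j(g_j)-k_j\cdot x-w(g)\le\beta(x)-\varepsilon|z|+1+o(1).
\]
The left side vanishes at $e$ and, by \eqref{beta}, is negative on $\partial E$ for
large $j$. This contradicts the minimality of $u_j$ on $g_jE$.
\end{proof}

For rational slopes there may be no room to bend. We use instead information along a
vertical segment. It is enough that at each end one of the two limits separates from
its test polynomial, and this need not be the same limit at both ends.

\begin{proposition}[Rational slopes]\label{rational}
Let $b\in\mathbb Q$, $\eta>0$ and $Z=\{|x|\le r_0\}\times[t_-,t_+]$, where $r_0>0$ and
$t_-<0<t_+$. Let $u$ be a minimal limit and $v$ a stable limit in a neighbourhood of
$Z$. Suppose that, for some $A$, $a$, $a'$, the functions
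\[
V=v-P_{A,b}-a\cdot x,\qquad U=u-P_{A-\eta\Id,\,b}-a'\cdot x
\]
vanish at $e$ and satisfy $U\le0\le V$ in $Z$, both inequalities being strict for
$x\ne0$. Then $U(0,t)=V(0,t)=0$ for at least one $t\in\{t_-,t_+\}$.
\end{proposition}
\begin{proof}
Otherwise we can partition the set of signs $\{+,-\}$ into $\Sigma$ and $\Sigma'$,
one of which may be empty, so that
\[
V(0,t_\iota)>0\ \text{ for }\iota\in\Sigma,\qquad
U(0,t_\iota)<0\ \text{ for }\iota\in\Sigma'.
\]
Fix a positive integer $H$ such that $bH\in\Z$ and $|z_{gs}-z_g|\le H/2$ whenever
$|x_g|\le r$ and $s\in S$. Define half columns and their end slabs by
\begin{align*}
C^\iota(T)&=\{g\in\Gamma:\ |x|\le r',\ 0\le\iota z\le T+H\},\\
B^\iota(T)&=\{g\in\Gamma:\ |x|\le r',\ T<\iota z\le T+H\}.
\end{align*}

\emph{Step 1: discrete contact points.} Let $v_j$ be the stable functions converging
to $v$ at the scales $R_j$. We claim that, along a subsequence, there are
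$g_j\in\Gamma$ and $a_j\in\R^m$ such that
\[
V_j(g)=v_j(g_jg)-v_j(g_j)-P_{A,b}(g)-a_j\cdot x
\]
has the following properties.
\begin{itemize}
\item[(a)] For each fixed $g$ and large $j$, we have $g_jg\in D_{R_j}Z$ and
$V_j(g)\ge-1$.
\item[(b)] For $\iota\in\Sigma$ there are $T_j^\iota\to\infty$ such that, for large
$j$, both conclusions of (a) hold throughout $C^\iota(T_j^\iota)$, and $V_j\ge L$ on
$B^\iota(T_j^\iota)$.
\end{itemize}
Let $\psi(t)=\sum_{\iota\in\Sigma'}(\iota t)_+^2$. The function $V+\psi(z)$ has
minimum zero on $Z$, attained only in $\{0\}\times(t_-,t_+)$. Let $g_j=(x_j,z_j)$
minimize
\[
v_j-P_{A,b}-R_j\,a\cdot x+R_j^{-2}\psi(z)\qquad\text{on }\Gamma\cap D_{R_j}Z .
\]
Along a subsequence, $D_{1/R_j}g_j$ tends to an interior point $(0,t_0)$ of $Z$ with
$V(0,t_0)=\psi(t_0)=\psi'(t_0)=0$.

Put $\alpha_j=\frac12\omega(x_j,x)$, a linear function of $x$ of norm $o(R_j)$. We
have $\psi(z_j+\alpha_j)\le\psi(z_j)+\psi'(z_j)\alpha_j+\alpha_j^2$. Compare the
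values of the minimized function at $g_jg$ and $g_j$, use \eqref{cocycle}, and collect
all terms linear in $x$ into $a_j\cdot x$. Then $|a_j|=O(R_j)$, and
\begin{equation}\label{column}
V_j(g)\ge-R_j^{-2}\alpha_j^2
-R_j^{-2}\bigl(\psi(z_j+\alpha_j+z)-\psi(z_j+\alpha_j)\bigr)
\end{equation}
whenever $g_jg\in D_{R_j}Z$. For fixed $g$ the right side tends to $-\psi'(t_0)z=0$,
which proves (a).

For $\iota\in\Sigma$, choose $t'$ strictly between $t_0$ and $t_\iota$ with
$V(0,t')>0$, and set $T_j^\iota=R_j^2|t'-t_0|$. The sets
$D_{1/R_j}(g_jC^\iota(T_j^\iota))$ converge to the segment from $(0,t_0)$ to
$(0,t')$, which is interior to $Z$. Since $\iota\notin\Sigma'$, the function $\psi$ is
nonincreasing in the direction $\iota$. So \eqref{column} gives $V_j\ge-o(1)$
uniformly on $C^\iota(T_j^\iota)$. On the end slab, $R_j^{-2}V_j\to V(0,t')>0$
uniformly. This proves (b).

The argument used only the convergence of $v_j$. It applies equally to $-U$, with
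$\Sigma$ and $\Sigma'$ exchanged. If $u_i$ are the minimal functions converging to
$u$, we get $g_i'$ and $a_i'$ such that
\[
U_i(g)=u_i(g_i'g)-u_i(g_i')-P_{A-\eta\Id,\,b}(g)-a_i'\cdot x
\]
satisfies the analogues of (a) and (b), with the bounds $U_i\le1$ and $U_i\le-L$, and
with lengths $\widetilde T_i^\iota$ for $\iota\in\Sigma'$.

\emph{Step 2: extension of one column.} The two sequences of scales are unrelated. We
shall fix $j$ and extend $V_j$ in the directions of $\Sigma'$.

Let $\iota\in\Sigma'$. The slabs $B_k=B^\iota(kH)$, $k\ge1$, are translates of each
other, so they have the same word diameter. At any fixed vertex,
$\Delta V_j\le d-1-\LL P_{A,b}$ for large $j$. By (a) and \eqref{harnack}, there is
$L'$ independent of $k$ such that, for each $k$ and all sufficiently large $j$,
\begin{equation}\label{slab}
\min_{B_k}V_j<L\quad\Longrightarrow\quad-1\le V_j\le L'\ \text{ on }B_k .
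\end{equation}
Take $N>(L'+2)^{\#B_1}$ for each $\iota\in\Sigma'$. Fix $j$ so large that (b) holds,
that the conclusions of (a) hold on $C^\pm(NH)$, and that \eqref{slab} holds for
$k\le N$.

Call the directions $\iota\in\Sigma$ \emph{closed}, and put $T^\iota=T_j^\iota$ for
them. Call $\iota\in\Sigma'$ closed if $V_j\ge L$ on some $B_k$ with $k\le N$, and
then put $T^\iota=kH$.

If $\iota$ is not closed, then $-1\le V_j\le L'$ on $B_1,\dots,B_N$. Moreover
$V_j(g\tau^H)-V_j(g)\in\Z$, since $bH\in\Z$. By the choice of $N$ there are $k<k'$
such that the restrictions of $V_j$ to $B_k$ and $B_{k'}$ agree after translation.
Keep $V_j$ on $\{0\le\iota z\le k'H\}$, and continue it so that it has period
$(k'-k)H$ on the half column $\{|x|\le r',\ \iota z>kH\}$. The continuation still
agrees with $V_j$ up to $\iota z=(k'+1)H$.

Let $W$ be the function obtained by doing this in every direction which is not closed.
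Consider it on the set where $|x|\le r'$ and $\iota z\le T^\iota+H$ for all closed
$\iota$. There
\begin{equation}\label{W}
W(e)=0,\qquad W\ge-1,\qquad W\ge L\ \text{ on }B^\iota(T^\iota)
\text{ for closed }\iota .
\end{equation}
A vertex with $|x|\le r$ and its neighbours occupy a vertical range of length at most
$H$. On such a set, $W$ is therefore a vertical translate of a piece of $V_j$.
Vertical translation changes $P_{A,b}$ only by a constant. Consequently
$w=W+P_{A,b}+a_j\cdot x$ is stable at every vertex with $|x|\le r$ and
$\iota z\le T^\iota$ for all closed $\iota$.

\emph{Step 3: comparison.} Now take $i$ large. The directions which are not closed
belong to $\Sigma'$, and for them we put $T^\iota=\widetilde T_i^\iota$. Let
\[
E=\{g\in\Gamma:\ |x|\le r,\ -T^-\le z\le T^+\}.
\]
The lengths in the closed directions do not depend on $i$. By Step 1, $U_i\le1$ on
$E\cup\partial E$, and $u_i$ is minimal on $g_i'E$. Choose $k\in\Z^m$ with
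$|a_i'-a_j-k|\le\sqrt m$. Then
\[
u_i(g_i'g)-u_i(g_i')-k\cdot x-w(g)\le U_i(g)-W(g)+\beta(x),
\]
and the left side vanishes at $e$. At a point of $\partial E$ with $|x|>r$, the right
side is at most $-1$ by \eqref{beta} and \eqref{W}. Every other point of $\partial E$
lies in a slab $B^\iota(T^\iota)$, where $W\ge L$ or $U_i\le-L$. There the right side
is at most $1-L+\beta\le-2$. This contradicts \eqref{minimal}.
\end{proof}

\begin{proposition}[Comparison]\label{comparison}
Let $u$ be a minimal limit and $v$ a stable limit on $\Omega$, possibly along
different sequences of scales. For every nonempty compact $K\subset\Omega$, the
maximum of $u-v$ over $K$ is attained on the boundary of $K$.
\end{proposition}
\begin{proof}
Suppose not. Choose an open neighbourhood $\Omega'$ of $K$ and a compact
neighbourhood $K'\subset\Omega$ of $\overline{\Omega'}$. For $g\in\Omega'$ put
\[
u^*(g)=\max_{h\in K'}\{u(h)-\lambda|hg^{-1}|^2\},\qquad
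v_*(g)=\min_{h\in K'}\{v(h)+\lambda|hg^{-1}|^2\}.
\]
The functions $u^*$ and $-v_*$ are semiconvex. As $\lambda\to\infty$, $u^*\to u$ and
$v_*\to v$ uniformly, and $hg^{-1}\to e$ uniformly for optimal $h$. If $h$ is optimal
for $u^*(g_0)$ and $\gamma=hg_0^{-1}$, then
$u(\gamma\,\cdot)-\lambda|\gamma|^2\le u^*$ on $\Omega'$, with equality at $g_0$. The
same applies to $v_*$. For large $\lambda$ we thus have:
\begin{itemize}
\item[$(*)$] for each $g_0\in\Omega'$ there are a minimal limit $\hat u\le u^*$ and a
stable limit $\hat v\ge v_*$ on $\Omega'$, with equality at $g_0$. They are left
translates of $u$ and $v$, up to constants.
\end{itemize}
Fix $\lambda$ large and $\eta>0$ small, and consider
\[
F_{\xi,\zeta}(g)=u^*(g\tau^\zeta)-v_*(g)+\eta|x|^2+\xi\cdot x,\qquad
M(\xi,\zeta)=\max_KF_{\xi,\zeta}.
\]
For $(\xi,\zeta)$ in a small closed ball $\mathcal B$ about the origin, all maximum
points lie in a fixed compact subset of the interior of $K$. At such a point $g$, the
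derivatives $\partial_zu^*(g\tau^\zeta)$ and $\partial_zv_*(g)$ exist and agree. We
call their value the \emph{slope} of $g$. Replacing $u^*$ by a small vertical
translate preserves $(*)$ near $K$, so we may move any given value of $\zeta$ to $0$.

\emph{Case 1: some maximum point $g_0$ has irrational slope $b$.} Assume $\zeta=0$.
By the theorems of Alexandrov and Jensen there are $g_i\to g_0$ at which $u^*$ and
$v_*$ are twice differentiable and $\nabla^2F_{\xi,0}(g_i)\le o(1)\Id$. Together with
semiconvexity, this bounds both Hessians. Along a subsequence,
\[
Jv_*(g_i)\to(A,b),\qquad Ju^*(g_i)\to(A',b),\qquad A'\le A-2\eta\,\Id .
\]
For $\kappa>0$, the second order Taylor polynomial of $v_*$ at $g_i$, minus
$\kappa|g-g_i|^2$, touches the corresponding $\hat v$ from below. By
Proposition~\ref{super} and the closedness of $\Adm$, we get $(A,b)\in\Adm$. Likewise
the Taylor polynomial of $u^*$, plus $\kappa|g-g_i|^2$, touches $\hat u$ from above.
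For large $i$ and small $\kappa$ this contradicts Proposition~\ref{irrational}.

\emph{Case 2: all slopes are rational.} For each $b\in\mathbb Q$, the parameters
admitting a maximum point of slope $b$ form a closed subset of $\mathcal B$. By
Baire's theorem one of these sets has an interior point. We may assume that it
contains $O\times[-\rho,\rho]$, where $O\subset\R^m$ is an open ball, and that $O$
and $\rho$ are as small as we wish.

For $\xi\in O$, the Lipschitz function $M(\xi,\cdot)$ is touched from below, at each
point of $(-\rho,\rho)$, by a function with derivative $b$ there. Hence
\[
M(\xi,\zeta)=M(\xi,0)+b\zeta\qquad(|\zeta|\le\rho).
\]
Put $\tilde u=u^*-bz$ and $\tilde v=v_*-bz$. If $(x,z)$ maximizes $F_{\xi,0}$,
evaluating $F_{\xi,\zeta}$ at $(x,z)$ and at $(x,z-\zeta)$ gives
\begin{equation}\label{flat}
\tilde u(x,t)\le\tilde u(x,z),\qquad\tilde v(x,t)\ge\tilde v(x,z)
\qquad\text{for }|t-z|\le\rho .
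\end{equation}

Let $Y$ be the set of those $x$ for which some $(x,z)$ maximizes some $F_{\xi,0}$ with
$\xi\in O$. We show that $Y$ has positive outer measure. At such a point,
semiconvexity gives $F_{\xi,0}(x+y,z)\ge M(\xi,0)-C|y|^2$ for small $y$. For
$\xi'\in O$, the choice $y=(\xi'-\xi)/(2C)$ yields
\[
M(\xi',0)\ge M(\xi,0)+(\xi'-\xi)\cdot x+\frac{|\xi'-\xi|^2}{4C}.
\]
If $x'$ corresponds to $\xi'$, adding the symmetric inequality gives
$|\xi-\xi'|\le2C|x-x'|$. Thus $O$ is a Lipschitz image of $Y$, which proves the claim.

Fix $x\in Y$ and its parameter $\xi$. On the compact set of heights $z$ for which
$(x,z)$ is a maximum point, consider the equivalence relation generated by
$|z-z'|\le\rho$. Take one class, with least element $z_1$ and greatest element $z_2$.
By \eqref{flat}, $\tilde u(x,\cdot)$ and $\tilde v(x,\cdot)$ are constant on it.
Choose a closed interval $I$ with rational endpoints in $(z_1-\rho,z_1)$ and
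$(z_2,z_2+\rho)$. Each point of $I$ is within distance $\rho$ of the class, so
\begin{equation}\label{facet}
\tilde u(x,t)\le\tilde u(x,z_1),\qquad\tilde v(x,t)\ge\tilde v(x,z_1)
\qquad\text{for }t\in I .
\end{equation}
The endpoints of $I$ are not heights of maximum points. Hence at each endpoint at
least one inequality in \eqref{facet} is strict.

There are countably many such intervals, so the same $I$ serves for all $x$ in a set
$Y'\subset Y$ of positive outer measure. Near $Y'$ define
\[
\bar u(x)=\max_{t\in I}\tilde u(x,t),\qquad\bar v(x)=\min_{t\in I}\tilde v(x,t).
\]
Then $\bar u$ and $-\bar v$ are semiconvex. Choose $x_0\in Y'$ at which $Y'$ has outer
density one and both functions are twice differentiable, and let $\xi_0$ be its
parameter. By \eqref{facet}, the function $\bar u-\bar v+\eta|x|^2+\xi_0\cdot x$ is at
most $M(\xi_0,0)$ on $Y'$, with equality at $x_0$. By the density property its
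gradient at $x_0$ vanishes and its Hessian is nonpositive. Setting
$A=\nabla^2\bar v(x_0)-\frac\eta2\Id$, we get
\[
\nabla^2\bar v(x_0)>A,\qquad\nabla^2\bar u(x_0)<A-\eta\,\Id .
\]

Let $g_0=(x_0,z_1)$, with $z_1$ the height chosen for $x_0$, and take $\hat u,\hat v$
from $(*)$. Choose $t_-<0<t_+$ so that $z_1+t_\pm$ are interior to $I$, and so close
to its endpoints that the strict inequalities in \eqref{facet} persist. If $r_0$ is
small and $Z=\{|x|\le r_0\}\times[t_-,t_+]$, all points of $g_0Z$ have height in $I$.
By the expansions of $\bar u$ and $\bar v$ at $x_0$, the functions
\[
\hat u(g_0\,\cdot)-\hat u(g_0),\qquad\hat v(g_0\,\cdot)-\hat v(g_0)
\]
satisfy the hypotheses of Proposition~\ref{rational} on $Z$; the term
$\frac b2\omega(x_0,x)$ is absorbed in the linear parts. But at each of the two ends
either $U<0$ or $V>0$. This contradicts that proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
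Let $u$ and $v$ be two limits given by Lemma~\ref{compact}. For $\lambda>1$, the
function $v_\lambda=\lambda^2v\circ D_{1/\lambda}$ is a nonnegative stable limit, and
$v_\lambda\ge\lambda^Q\Phi-C$. Hence $u-v_\lambda\to-\infty$ at $e$. Suppose that
$\mu=\sup(u-v_\lambda)>0$. Then $K=\{u-v_\lambda\ge\mu/2\}$ is a compact subset of
$\{u>0\}$, and $u-v_\lambda=\mu/2$ on its boundary. This contradicts
Proposition~\ref{comparison}.

So $u\le v_\lambda$, and $\lambda\downarrow1$ gives $u\le v$. By symmetry $u=v$. The
density $\sigma=\delta_e+\LL u$ is then unique as well, and the whole sequence
converges.
\end{proof}

\section{Proof of Theorem~\ref{main2}}\label{proof2}

From now on the graph is the standard one. Its quotient by the vertical translations
is the square lattice, and Thomae's function comes from Euler's formula.

\begin{lemma}\label{euler}
If $(A,b)\in\Adm$, then $\tr A\le2+\Theta(b)$.
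\end{lemma}
\begin{proof}
Let $w=P_{A,b}+a\cdot x+f$ be stable, with $f\ge0$. Its increments define an
antisymmetric function on the oriented edges of $\Z^2$. A counterclockwise circuit
around a unit square lifts to a path from $g$ to $g\tau$, so the increments along it
add up to $b$.

Consider a box of $k\times k$ vertices, and the plane graph formed by these vertices
and the rigid edges of the box, that is, those with integer increment. If a bounded
face consists of $N$ unit squares, summing over them gives $Nb\in\Z$. Thus there are
at most $\Theta(b)k^2$ bounded faces. By Euler's formula there are at most
$(1+\Theta(b))k^2$ rigid edges. So at least $(1-\Theta(b))k^2-2k$ of the $2k(k-1)$
edges of the box are not rigid.

Rounding up never decreases an increment, and $\lceil t\rceil+\lceil-t\rceil=1$ for
$t\notin\Z$. Summing the stability inequality over the box, we obtain
\[
k^2\tr A+\sum_{\rm box}\Delta f+(1-\Theta(b))k^2-2k\le3k^2 .
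\]
If $f_k(x)$ is the average of $f$ over the box translated by $x$, it follows that
\[
\Delta f_k\le2+\Theta(b)-\tr A+2/k\qquad\text{on }\Z^2 .
\]
Since $f_k\ge0$, the function $f_k+\varepsilon|x|^2$ has a minimum, where
$\Delta f_k\ge-4\varepsilon$. Let $\varepsilon\to0$ and $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
(i) The lower bound is the classical edge count, see \cite[Section 3]{LPS1}. Assign
each edge whose endpoints both topple to the endpoint whose last toppling comes first.
A vertex ends with at least as many chips as edges assigned to it. There are two edges
per vertex, so Theorem~\ref{main1} gives $\int\sigma\phi\ge2\int\phi$ for every
continuous $\phi\ge0$ with compact support in $\{u>0\}$. Thus $\sigma\ge2$ a.e.\
there. Horizontal derivatives of a Sobolev function vanish a.e.\ on its level sets,
so Theorem~\ref{green}(iii) gives $\sigma=0$ a.e.\ in $\{u=0\}$.

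For the upper bound fix $p>4$, and let $g_0\ne e$ be an $L^p$ Lebesgue point, with
respect to homogeneous balls, of all the $X_iX_ju$. There is a unique pair $(A,b)$
with $X_iX_jP_{A,b}=X_iX_ju(g_0)$ for all $i,j$. For a.e.\ $g_0$ we have
$\tr A=\sigma(g_0)$ and $b=\partial_zu(g_0)$. Put
$u^\kappa(g)=\kappa^{-2}u(g_0D_\kappa g)$. Then $X_iX_j(u^\kappa-P_{A,b})\to0$ in
$L^p_{\rm loc}$ as $\kappa\to0$.

Apply the Poincar\'e inequality to the first horizontal derivatives, and then Morrey's
inequality, which for $p>Q$ bounds the oscillation on a ball by the $L^p$ norm of the
horizontal gradient on a larger ball (see \cite{HK}). We obtain affine functions
$l_\kappa(x)$ such that $u^\kappa-l_\kappa\to P_{A,b}$ uniformly on a neighbourhood of
$e$. Given $\varepsilon>0$, the function
$u^\kappa-l_\kappa-P_{A,b}+\varepsilon|g|^2$ has an interior minimum there for small
$\kappa$. As $u^\kappa$ is a stable limit, Proposition~\ref{super} puts $(A,b)$ within
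distance $C\varepsilon$ of $\Adm$. Hence $(A,b)\in\Adm$, and Lemma~\ref{euler} gives
\eqref{thomae}.

\medskip
(ii) Suppose instead that $\sigma=2\chi_{\{u>0\}}$ a.e. Rotations about the vertical
axis preserve $\LL$ and $\Phi$. If $u'$ is a rotation of $u$, then $u-u'$ extends to a
continuous function with compact support and bounded sub-Laplacian, and
$\LL(u-u')\ge0$ on $\{u>u'\}$. Testing with $(u-u')_+$ gives $u\le u'$. Thus $u$
depends only on $\varrho=|x|$ and $z$, and for $\varrho>0$ it solves the elliptic
equation
\[
u_{\varrho\varrho}+\frac1\varrho u_\varrho+\frac{\varrho^2}4u_{zz}=2\chi_{\{u>0\}} .
\]
Let $\varrho_0\in(0,\infty)$ be the supremum of $|x|$ on $\{u>0\}$. We claim that
\begin{equation}\label{rim}
u(x,z)\le\tfrac54(\varrho_0-|x|)_+^2
\qquad\text{for all }z\text{ and all }|x|\text{ close to }\varrho_0 .
\end{equation}
Otherwise the inequality fails at points $(\varrho_0-\kappa_j,z_j)$ with
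$\kappa_j\downarrow0$. The functions
\[
(y,t)\mapsto\kappa_j^{-2}\,
u\bigl(\varrho_0+\kappa_jy,\ z_j+\tfrac12\varrho_0\kappa_jt\bigr)
\]
are nonnegative and vanish for $y\ge0$. By the Harnack inequality and interior
elliptic estimates, a subsequence converges locally uniformly to a function $h\ge0$ of
at most quadratic growth with $h_{yy}+h_{tt}=2\chi_{\{h>0\}}$ in $\R^2$. Such global
solutions of the obstacle problem are convex \cite{Caf}. Hence $h_{yy}\le2$. As $h=0$
for $y\ge0$, we get $h(-1,0)\le1$, whereas $h(-1,0)\ge5/4$ by construction. This
proves \eqref{rim}.

The polynomial $x_1^2+x_1x_2+\frac12x_2(x_2+1)$ is integer valued on $\Gamma$ and has
Laplacian $3$. It follows that, for every $y\in\R^2$,
\[
v_y(x,z)=\tfrac12A(x-y)\cdot(x-y),\qquad A=\begin{pmatrix}2&1\\1&1\end{pmatrix},
\]
is a stable limit. The matrix $A$ is positive definite, with largest eigenvalue
$(3+\sqrt5)/2>5/2$. Let $\nu$ be a corresponding unit eigenvector and
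$y_0=\varrho_0\nu$. Since $(\varrho_0-|x|)_+\le|(x-y_0)\cdot\nu|$, \eqref{rim} shows
that, for small $\varepsilon$, $u-v_{y_0}$ has a negative upper bound on
$\{|x-y_0|=\varepsilon\}$.

By rotation invariance there are $y$ arbitrarily close to $y_0$ with $u(y,z)>0$ for
some $z$. For such $y$ and large $T$, the function $u-v_y$ has a positive maximum
$\mu$ on the cylinder $\{|x-y_0|\le\varepsilon,\ |z|\le T\}$ and is nonpositive on its
boundary. The part of the cylinder where $u-v_y\ge\mu/2$ is a compact subset of
$\{u>0\}$ on which Proposition~\ref{comparison} fails. This contradiction, together
with (i), proves (ii).

\medskip
(iii) By Lemma~\ref{compact} and Proposition~\ref{super}, $u$ belongs to the class in
question. Supersolutions are preserved by left translations, by adding constants and
by $v\mapsto\lambda^2v\circ D_{1/\lambda}$. Apart from these invariances, the proof of
the inequality $u\le v$ in Section~\ref{proof1} uses that $v$ is a stable limit only
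through Propositions~\ref{super} and~\ref{rational}. The latter is applied to
translates of $u$ inside $\{u>0\}$, where $\LL u\ge2$. So it suffices to prove
Proposition~\ref{rational} when $v$ is a supersolution and $u$ is a minimal limit with
$\LL u\ge2$.

In the notation of that proposition, suppose first that $V(0,t_\iota)>0$ for some sign
$\iota$. For a small irrational $\gamma>0$, the function $V-\iota\gamma z$ is positive
on the boundary of $Z$ and vanishes at $e$. It has an interior minimum, so
$(A,b+\iota\gamma)\in\Adm$, and Lemma~\ref{euler} gives $\tr A\le2$. Then
$\LL U\ge2\eta$ in the sense of distributions. Smooth averages of small left
translates of $U$ satisfy the same inequality. After subtraction of $|g|^4$ they have
local maxima tending to $e$, which is impossible.

Hence $V(0,t_\pm)=0$. If the conclusion of the proposition failed, we would have
$U(0,t_\pm)<0$, and could take $\Sigma'=\{+,-\}$. As $V$ has a minimum at $e$, we have
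$(A,b)\in\Adm$. Step 3 of the proof now applies with no closed direction, with $w$ the
function in Definition~\ref{admissible} and $W=f$, and gives the same contradiction.
\end{proof}

\end{document}
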